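# Sets of positive volume are non-removable for quasiconformal mappings in $\mathbb R^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every set of positive measure in $\mathbb R^n$, $n\ge2$, contains a totally disconnected compact null set that is not removable for quasiconformal homeomorphisms. Every nowhere dense compact set can be sent to a null set by a homeomorphism that is quasiconformal off it. In both results the dilatation can be arbitrarily close to $1$. We also extend Bishop's non-removable set for locally biLipschitz maps to all dimensions and to constants arbitrarily close to $1$.

## 1. Statement of results

Can a set of positive volume be removable for quasiconformal mappings? A compact set $E\subset\mathbb R^n$ is *removable* if quasiconformality off $E$ forces a homeomorphism of $\mathbb R^n$ to be quasiconformal everywhere. In the plane the answer is no, by the measurable Riemann mapping theorem, but that tool is not available for $n\ge3$. Bishop [3] built a totally disconnected non-removable set of dimension $2$ in $\mathbb R^3$, and asked whether every set of positive volume there is non-removable. Ntalampekos and Wu [16] list the problem as open. We answer it in all dimensions.

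For an invertible matrix put $H(M)=|M|\,|M^{-1}|$, using the operator norm. Write $H_f=H(Df)$ and $J_f=\det Df$. We say that $f$ is *$h$-quasiconformal off $E$* if, off $E$, it is $C^\infty$ with $J_f>0$ and $H_f\le h$. Throughout, $n\ge2$ and $\eta>0$ are arbitrary.

**Theorem 1.1.** *Every measurable set of positive measure in $\mathbb R^n$ contains a totally disconnected compact set $E$ of measure zero for which some homeomorphism of $\mathbb R^n$ is $(1+\eta)$-quasiconformal off $E$ but is not quasiconformal. In particular, no compact set of positive measure is removable.*

Ntalampekos and Wu [16, Question 1], following [2, Question 3], asked more: can a compact set of positive measure, or at least a part of it of positive measure, be sent to a null set by a homeomorphism quasiconformal off the set? Kaufman and Wu [11] had given a partial answer in the plane. A set with interior cannot be sent to a null set, and this is the only obstruction.

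**Theorem 1.2.** *If $K\subset\mathbb R^n$ is compact and nowhere dense, there is a homeomorphism $f$ of $\mathbb R^n$, equal to the identity outside a compact set, that is $(1+\eta)$-quasiconformal off $K$ and satisfies $|f(K)|=0$.*

In the plane we may follow $f$ by the quasiconformal map whose Beltrami coefficient is that of $f^{-1}$. That map preserves null sets, so we obtain the following.

**Corollary 1.3.** *Every nowhere dense compact planar set is sent to a set of zero area by some homeomorphism of the plane that is conformal off the set.*

The main theorem of [3] is the case $n=3$ of our next result, with an unspecified constant in place of $1+\eta$. Here $\mathcal H^\varphi$ is Hausdorff measure with gauge $\varphi$.

**Theorem 1.4.** *Let $\varphi(t)=o(t^{n-1})$. There are a totally disconnected compact set $E\subset\mathbb R^n$ and a homeomorphism $f$ of $\mathbb R^n$ such that $f$ is smooth and locally $(1+\eta)$-biLipschitz off $E$, $f$ is not quasiconformal, and $\mathcal H^\varphi(E)=\mathcal H^\varphi(f(E))=0$.*

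For $n\ge3$ none of the three theorems holds with $\eta=0$. Indeed, a totally disconnected compact set has connected dense complement, and Liouville's theorem applies. The gauge $t^{n-1}$ is not allowed in Theorem 1.4, by [18, Theorem 35.1].

Theorem 1.1 is false for locally biLipschitz maps. If $C$ is a Cantor set of positive length, every compact null subset of $C^n$ has quasiconvex complement, so it is removable for that class by [3, Lemma 7.1]. We do not decide whether a set of positive volume can itself be removable for locally biLipschitz maps.

Our substitute for the measurable Riemann mapping theorem is Proposition 4.1. A special case says that any diffeomorphism can be made almost conformal on any set of small volume.

**Corollary 1.5.** *Let $g$ be a diffeomorphism of $\mathbb R^n$ equal to the identity outside a compact set. There is an $L$ such that, for every bounded open $U$ with $|U|\le1/L$, some $L$-biLipschitz homeomorphism $f$ is smooth with $H_f\le1+\eta$ on $U$ and equals $g$ outside a set of measure at most $L|U|$.*

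The proof combines two known phenomena.

The first is that a set of small volume can be compressed by a Lipschitz map close to the identity. For the plane see [1], and for related results on singular measures see [5]. In all dimensions this follows from Gáspár's solution of Laczkovich's problem [6]. Lemma 2.1 is essentially contained in his work, though we give a different proof. Compression lowers the distortion whenever the derivative of the distortion function is an invertible matrix.

For $n\ge3$ that derivative is sometimes singular. There we use Iwaniec's discovery [10] that $H$ is not rank-one convex (see also [7]), together with corrugations in the manner of Nash and Kuiper [15, 12]. The proof of Theorem 1.4 follows the plan of [3], with corrugations replacing the flexible squares used there.

The sections are as follows.

- **Section 2** builds a vector field that compresses a sparse set.
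- **Section 3** studies a smooth version of $H$.
- **Section 4** makes a map almost conformal on a sparse set.
- **Section 5** enlarges any non-empty open set to a definite volume.
- **Section 6** proves Theorems 1.1 and 1.2.
- **Section 7** proves Theorem 1.4.

## 2. Compressing a sparse set

The letters $U,V,W$ denote bounded open sets, and $d_W(x)=\operatorname{dist}(x,\mathbb R^n\setminus W)$. All constants may depend on $n$, and $C_n,c_n>0$ depend on nothing else. Diffeomorphisms are $C^\infty$ and preserve orientation.

For $0<\tau<1$, call an open ball $B$ *$\tau$-heavy for $V$* if $|B\cap V|>\tau|B|$. Let $V^\tau$ be the union of these balls. It is a bounded open set containing $V$, and $|V^\tau|\le5^n|V|/\tau$ by the Vitali lemma. Moreover,

$$\text{each $\tau$-heavy ball for $V^\sigma$ lies in a $15^{-n}\sigma\tau$-heavy ball for $V$.}\tag{2.1}$$

To see this, let $B$ be $\tau$-heavy for $V^\sigma$. If $B$ meets a larger $\sigma$-heavy ball $B'$ for $V$, use $3B'$. Otherwise the Vitali lemma gives $|B\cap V^\sigma|\le5^n|V\cap3B|/\sigma$, and we use $3B$.

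If $V^\tau\subset W$, no ball leaving $W$ is $\tau$-heavy. Hence for $x\in W$,

$$|V\cap B(x,d_W(x))|\le\tau|B(x,d_W(x))|,\qquad d_V(x)\le\tau^{1/n}d_W(x).\tag{2.2}$$

For $0<\delta\le1/4$, a *$\delta$-partition* of $W$ is a Whitney partition of unity $\{\phi_i\}$ subordinate to balls $B(x_i,\delta d_W(x_i))$ of overlap at most $C_n$, with $|D^k\phi_i|\le C_n(\delta d_W)^{-k}$ for $k=1,2$. See [17, Chapter VI].

**Lemma 2.1.** *If $|V|\le|B(0,r)|$, there is a $C_n$-Lipschitz vector field $v$ on $\mathbb R^n$ with $|v|\le C_nr$ and $\operatorname{div}v\le-3$ almost everywhere on $V$.*

*Proof.* By Arzelà–Ascoli it suffices to obtain the divergence bound on a given open $V'$ with $\overline{V'}\subset V$. Consider those $t\in[0,1]$ for which some $1$-Lipschitz $P:\mathbb R^n\to\mathbb R^n$ satisfies
$$|P-\mathrm{id}|\le tr,\qquad |\det DP|\le e^{-t}\ \text{ a.e. on }V'.$$
This set contains $0$. It is closed, by weak continuity of Jacobians. Let $t$ be its maximum, and suppose $t<1$.

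The compact set $Y=P(\overline{V'})$ has measure less than $|B(0,r)|$. Choose $W\supset Y$ with $|W|=|B(0,r')|$ and $r'\le r$. By the theorems of Brenier and McCann [4, 13], there is a convex $r'$-Lipschitz function $u$ on $\mathbb R^n$ whose gradient transports Lebesgue measure on $W$ to Lebesgue measure on $B(0,r')$, and $\det D^2u=1$ a.e. on $W$. The arithmetic–geometric mean inequality gives $\Delta u\ge n$ in $W$ as distributions.

After mollifying, $u$ is smooth, convex and $r$-Lipschitz, $D^2u$ is bounded, and $\Delta u\ge n$ on $Y$. For small $s>0$ the map $\mathrm{id}-s\nabla u$ is $1$-Lipschitz, moves points at most $sr$, and has Jacobian in $[0,e^{-s}]$ on $Y$. Composing it with $P$ contradicts the maximality of $t$.

So $t=1$. Almost everywhere on $V'$ the least singular value of $DP$ is at most $e^{-1/n}$, whence $\operatorname{tr}DP\le n-1+e^{-1/n}$. Take $v=C_n(P-\mathrm{id})$. ∎

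**Lemma 2.2.** *Suppose $\tau\le c_n$ and $V^\tau\subset W$. There is a $C_n$-Lipschitz field $v$ on $\mathbb R^n$ with $|v|\le C_n\tau^{1/n}d_W$ that is smooth on $V$ and satisfies there*
$$\operatorname{div}v\le-1,\qquad |D^2v|\le C_n/d_V .$$

*Proof.* Take a $\frac14$-partition $\{\phi_i\}$ of $W$. Apply Lemma 2.1 to the part of $V$ in the $i$th ball. By (2.2) this gives a field $v_i$ with $|v_i|\le C_n\tau^{1/n}d_W(x_i)$. Then $v^0=\sum\phi_iv_i$, extended by zero, is $C_n$-Lipschitz, satisfies $|v^0|\le C_n\tau^{1/n}d_W$, and has $\operatorname{div}v^0\le-3+C_n\tau^{1/n}\le-2$ a.e. on $V$.

Now take a $\frac14$-partition $\{\phi'_i\}$ of $V$, and let $v^0_i$ be the mollification of $v^0$ at radius $\theta d_V(x_i')$. Put $v=\sum\phi_i'v_i^0$ on $V$ and $v=v^0$ elsewhere. On $V$,
$$Dv=\sum\phi_i'Dv_i^0+\sum(v_i^0-v^0)\otimes\nabla\phi_i',$$
and the second sum is at most $C_n\theta$. Fix $\theta$ small, depending on $n$. Since $|v-v^0|\le C_nd_V$, all the assertions follow from (2.2) and the usual bounds for mollifiers. ∎

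## 3. A smooth distortion function

Let $p$ be a positive even integer. For a matrix $M$ with $\det M>0$ and singular values $\sigma_1\ge\dots\ge\sigma_n$, put
$$\kappa(M)=\frac1p\log\sum\sigma_i^p+\frac1p\log\sum\sigma_i^{-p}.$$
This function is smooth and homogeneous of degree zero, and
$$H\le e^\kappa\le n^{2/p}H.\tag{3.1}$$
Define a matrix $S(M)$ and a quadratic form $q_M$, both homogeneous of degree zero in $M$, by
$$\kappa(M(I+X))=\kappa(M)+\langle S(M),X\rangle+\tfrac12q_M(X)+O(|X|^3).\tag{3.2}$$
Here $\langle S,X\rangle=\operatorname{tr}S^TX$, and the error is uniform when $H(M)$ is bounded. We write $a\otimes\xi$ for the map $x\mapsto(\xi\cdot x)a$.

**Lemma 3.1.** *Let $1<h<R$ and let $p$ be large, depending on $h$ and $R$. If $h\le H(M)\le R$ and $S(M)$ is singular, there are vectors $a,\xi$ with*
$$S(M)\xi\ne0,\qquad a\cdot S(M)\xi=0,\qquad q_M(a\otimes\xi)<0.$$

*Proof.* We have $S(M)=M^T\nabla\kappa(M)$ and $M(I+ta\otimes\xi)=M+t(Ma)\otimes\xi$. So it suffices to find $a,\xi$ such that $\nabla\kappa(M)\xi\ne0$ and $k(t)=\kappa(M+ta\otimes\xi)$ satisfies $k'(0)=0>k''(0)$. By orthogonal invariance, assume $M=\operatorname{diag}(\sigma_i)$.

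Write $\kappa=\Gamma(s_1,\dots,s_n)$ with $s_i=\log\sigma_i$. Put $\alpha_i=\sigma_i^p/\sum\sigma_l^p$ and $\beta_i=\sigma_i^{-p}/\sum\sigma_l^{-p}$. The partial derivatives of $\Gamma$ satisfy
$$\Gamma_i=\alpha_i-\beta_i,\qquad|\Gamma_{il}|\le p(\alpha_i+\beta_i),$$
and $\nabla\kappa(M)=\operatorname{diag}(\Gamma_i/\sigma_i)$.

By hypothesis some $\Gamma_j$ vanishes. Rescale so that $\sigma_j=1$. Then $\sum\sigma_l^p=\sum\sigma_l^{-p}$, so $n^{-1/p}\le\sigma_1\sigma_n\le n^{1/p}$. For large $p$ it follows that
$$h^{1/3}\le\sigma_1\le R,\qquad R^{-1}\le\sigma_n\le h^{-1/3},\qquad \alpha_j=\beta_j\le h^{-p/3},$$
and that $\Gamma_1$ and $-\Gamma_n$ lie in $[1/2n,1]$. In particular $j\ne1,n$.

Put $\varepsilon=1/p$ and
$$a=a_1e_1+e_j+a_ne_n,\qquad a_i^2=\varepsilon^2\sigma_i/|\Gamma_i|\quad(i=1,n).$$
Let $O$ be the diagonal matrix with $1$ in place $j$ and $-1$ elsewhere, and let $\xi=Oa$. The first component of $\nabla\kappa(M)\xi$ is non-zero.

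The matrix $(M+ta\otimes\xi)O=MO+ta\otimes a$ is symmetric. Only a $3\times3$ block of it depends on $t$. At $t=0$ this block has eigenvalues $\lambda_1=-\sigma_1$, $\lambda_j=1$, $\lambda_n=-\sigma_n$, with gaps bounded below in terms of $h$. The perturbation formulas for simple eigenvalues give, at $t=0$,
$$\lambda_i'=a_i^2,\qquad\lambda_i''=2a_i^2\sum_{l\ne i}\frac{a_l^2}{\lambda_i-\lambda_l}.$$
The singular values are the absolute values of the eigenvalues. Hence $s_j'=1$ and, for $i=1,n$,
$$s_i'=-\frac{a_i^2}{\sigma_i},\qquad s_i''=\frac{2a_i^2}{\sigma_i(1+\sigma_i)}+O(\varepsilon^4),$$
with constants independent of $p$. Therefore $k'(0)=-\varepsilon^2+\varepsilon^2=0$, and
$$k''(0)=\sum\Gamma_is_i''+\sum\Gamma_{il}s_i's_l'
=2\varepsilon^2\Big(\frac1{1+\sigma_1}-\frac1{1+\sigma_n}\Big)+O(p\varepsilon^4)+O(ph^{-p/3}).$$
The first term is at most $-c(h)p^{-2}$, so $k''(0)<0$ for large $p$. ∎

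## 4. Making a map almost conformal on a sparse set

A homeomorphism $f$ of $\mathbb R^n$ is *$C$-regular on $W$* if it is smooth on $W$ and satisfies there
$$J_f>0,\qquad H_f\le C,\qquad |(Df)^{-1}|\,|D^2f|\le C/d_W.$$
This property passes to open subsets. It implies $|\nabla\log J_f|\le nC/d_W$. Integrating along segments gives, with $C'$ depending on $C$,
$$|Df(x)^{-1}Df(y)-I|\le C'\delta\quad\text{if }|x-y|\le\delta d_W(x),\ \delta\le1/C'.\tag{4.1}$$
By the inverse function theorem, $d_{f(W)}(f(x))\ge c(C)|Df(x)|d_W(x)$. The chain rule now gives the following *composition rule*. If $f$ is $C$-regular on $W$ and $g$ is $C$-regular on an open set containing $f(W)$, then $g\circ f$ is regular on $W$, with a constant depending only on $C$.

We shall later need to smooth our maps, so we keep track of a factorization. A map $F$ is *$L$-tame on $W$* if $F=\psi_1\circ\dots\circ\psi_N$, where:

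- $N\le L$, and each $\psi_i-\mathrm{id}$ is $\frac12$-Lipschitz on $\mathbb R^n$;
- for each $x\in W$, the map $\psi_i$ is smooth near $y=\psi_{i+1}\circ\dots\circ\psi_N(x)$, and $|D^2\psi_i(y)|\le L/d_W(x)$.

It is *supported in $Z$* if every $\psi_i$ is the identity off $Z$. Such an $F$ is a $2^L$-biLipschitz homeomorphism, and it is regular on $W$ with a constant depending on $L$. The composition rule also holds with "tame" in place of "regular".

**Proposition 4.1.** *Given $C\ge1$ and $1<h_0<h_1$, there are $\tau$ and $L$ with the following property. Suppose $f$ is $C$-regular on $W$ and $V^\tau\subset W$. Then there is a map $F$, $L$-tame on $V$ and supported in $\{x\in W:H_f(x)>h_0\}$, such that $f\circ F$ is $h_1$-regular on $V$ and $J_{f\circ F}\ge J_f/L$ on $V$.*

*Proof.* Fix $h_0<h_0'<h<h_1$ and $R=2\max(C,h_1)$. Take $p$ so large that Lemma 3.1 applies and $n^{2/p}<\min(2,h_1/h)$. Then $\kappa(Df)\le\log R$ on $W$.

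**Step 1: the moves.** The functions $\gamma,T,a,b$ of $M$ below are smooth, homogeneous of degree zero, and zero unless $h_0'<H(M)<2R$. A *move* is a function $\gamma\ge0$ together with data of one of two types:

- **(I)** a matrix function $T$ with $S^TT=\gamma I$;
- **(II)** a constant vector $\xi$ and vector functions $a,b$ with
$$a\cdot S\xi=0,\qquad q(a\otimes\xi)=-4\gamma,\qquad b\cdot S\xi=2\gamma.$$

If $h\le H(M_0)\le R$, some move has $\gamma(M_0)>0$. When $S(M_0)$ is invertible, take a bump function $\gamma$ and $T=\gamma(S^T)^{-1}$. Otherwise take $a_0,\xi$ from Lemma 3.1. Let $a(M)$ be a bump function times the projection of $a_0$ onto $(S(M)\xi)^\perp$, and put $\gamma=-q(a\otimes\xi)/4$ and $b=2\gamma S\xi/|S\xi|^2$.

By compactness and rescaling, we get moves $\gamma_1,\dots,\gamma_r$ with $\sum\gamma_i\ge1$ wherever $h\le H\le R$. In the rest of the proof, constants in $O(\cdot)$ depend only on $\kappa$ and these moves.

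**Step 2: performing one move.** We claim that for small $t>0$ and any $C_1$ there are $\tau_1$ and $C_2$ with the following property. Suppose $g$ is $C_1$-regular on $W'$, $H_g\le2R$ there, and $(W'')^{\tau_1}\subset W'$. Then for each move $\gamma$ there is a map $\psi=\mathrm{id}+w$, $C_2$-tame on $W''$, such that $w$ vanishes off $W'$ and near each point of $W'$ where $H_g\le h_0$, and on $W''$
$$D(g\circ\psi)=Dg\,(I+O(t)),\qquad\kappa(D(g\circ\psi))\le\kappa(Dg)-t^2\gamma(Dg)+O(t^3).\tag{4.2}$$

Write $d=d_{W'}$, and let $C'$ denote constants depending on $C_1$ and $t$. For $u=T,a,b$ put $\bar u=\sum\phi_i\,u(Dg(x_i))$, using a $\delta$-partition of $W'$. By (4.1), we can choose $\delta$, depending on $C_1$ and $t$, so that $|\bar u-u(Dg)|\le t^3$ and $\bar u$ vanishes near every point where $H_g\le h_0$. Also $|D^k\bar u|\le C'd^{-k}$ for $k=1,2$.

For a move of type I, let $v$ be the field of Lemma 2.2 for $W''\subset W'$, and put $w=t^2\bar Tv$. If $\tau_1$ is small, then
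$$Dw=X+O(t^3),\qquad X=t^2T(Dg)Dv .$$
On $W''$ we have $\langle S,X\rangle=t^2\gamma\operatorname{div}v\le-t^2\gamma$, while $q(X)=O(t^4)$.

For a move of type II, let $\rho$ be a regularized distance for $W'$ [17, Chapter VI]. Thus $\rho$ is smooth, comparable to $d$, and $|D^k\rho|\le C_nd^{1-k}$ for $k=1,2$. Choose $\zeta\in C_c^\infty(-1,1)$ with $\sum_{l\in\mathbb Z}\zeta(s-l)^2=1$. For a large number $N$ put
$$\zeta_l=\zeta(\log_2(1/\rho)-l),\qquad\theta_l=2^lN\,\xi\cdot x,\qquad c=\sum_l\zeta_l\cos\theta_l.$$
Only consecutive $\zeta_l$ overlap, so
$$c^2-\tfrac12=\sum_l\Big(\tfrac12\zeta_l^2\cos2\theta_l+\zeta_l\zeta_{l+1}(\cos\theta_l+\cos3\theta_l)\Big).$$
We may therefore write
$$tc\,\bar a+t^2(c^2-\tfrac12)\bar b=\sum_l\sum_{k=1}^3u_{l,k}\cos k\theta_l,$$
where $u_{l,k}$ is supported where $d$ is comparable to $2^{-l}$, and $|D^ju_{l,k}|\le C'2^{lj}$ for $j\le2$. Define
$$w=\sum_l\sum_{k=1}^3\frac{\sin k\theta_l}{k2^lN}\,u_{l,k}$$
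on $W'$, and $w=0$ elsewhere. Then $|w|\le C'd/N$ and $|D^2w|\le C'N/d$. If $N$ is large,
$$Dw=X+O(t^3),\qquad X=\big(tc\,a(Dg)+t^2(c^2-\tfrac12)b(Dg)\big)\otimes\xi.$$
The oscillating terms cancel in (3.2):
$$\langle S,X\rangle+\tfrac12q(X)=2t^2\gamma(c^2-\tfrac12)-2t^2\gamma c^2+O(t^3)=-t^2\gamma+O(t^3).$$

In both cases $w$ is $O(t)$-Lipschitz, and $|D^2w|\le C_2/d_{W''}$ on $W''$. Also $|w|/d$ can be made as small as we like, by the choice of $\tau_1$ or $N$. So (4.1) gives $Dg(\psi(x))=Dg(x)(I+O(t^3))$, and (4.2) follows from (3.2).

**Step 3: iteration.** A *cycle* consists of performing $\gamma_1,\dots,\gamma_r$ in turn, on decreasing open sets. Suppose $\kappa\le s\le\log R$ at the start, and let $M$ be the derivative at a point of the last set. During the cycle the derivative there stays of the form $M(I+O(t))$. So $\kappa$ changes by at most $-t^2\sum\gamma_i(M)+O(t^3)$.

Fix $t$ small. If $H(M)\ge h$, then $\kappa$ drops by at least $t^2/2$. If $H(M)<h$, then $\kappa$ ends below $\log h_1$, by (3.1). Thus a cycle replaces $s$ by $\max(s-t^2/2,\log h_1)$, and $H\le2R$ throughout. After $m$ moves, where $m$ depends only on $C,h_0,h_1$, we have $H\le h_1$.

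The regularity constants of the $m$ successive maps are determined in advance, by Step 2 and the composition rule. Choose $\tau'$ below all $m$ values of $\tau_1$, and so small that $(\tau')^{1/n}$ times the last regularity constant is at most $1$. Put
$$W_{m+1}=V,\qquad W_j=(W_{j+1})^{\tau'},\qquad\tau=(15^{-n}\tau')^{m+1}.$$
By (2.1), $W_0\subset V^\tau\subset W$. Perform the $j$th move on the pair $W_j\subset W_{j-1}$, and let $F=\psi_1\circ\dots\circ\psi_m$.

By induction, no move changes the map near a point where $H_f\le h_0$. The map $f\circ F$ has $H\le h_1$ on $W_m$. Since $d_V\le(\tau')^{1/n}d_{W_m}$, it is $h_1$-regular on $V$. The Jacobian bound follows from (4.2). ∎

For Corollary 1.5, take $V=U$, $W=U^\tau$, $h_1=1+\eta$ and $f=g\circ F$. If $|U|$ is small, then $d_W\le1$, so $g$ is regular on $W$ with a constant depending only on $g$.

## 5. Making the image of an open set large

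The conformal factor produced by Proposition 4.1 is controlled only up to a constant. We now show how to make it large on average.

We use the *disc theorem* [9, Chapter 8] in the following form. Let $D\subset\mathbb R^n$ be open and connected. Any orientation-preserving smooth embedding into $D$ of a neighborhood of finitely many disjoint closed cubes of $D$ agrees, near the cubes, with the end map of a compactly supported smooth isotopy of $D$.

**Lemma 5.1.** *Given $C$ and $h>1$, there is an $L$ with the following property. Let $f$ be $C$-regular on $W$, and let $\mu$ be a finite measure with compact support in $W$. Then there are a diffeomorphism $F$ and a union $G\subset W$ of finitely many disjoint closed cubes such that:*

1. *$F$ is $L$-tame on $W$ and supported in $\bigcup_{x\in\operatorname{supp}\mu}B(x,d_W(x)/2)$;*
2. *$\mu(G)\ge c_n\mu(W)$;*
3. *on each cube of $G$ we have $H_{f\circ F}\le h$, and $J_f$ and $J_{f\circ F}$ are within a factor $2$ of the same constant.*

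*Proof.* Fix $\delta$ small, depending on $C$ and $h$. Take a maximal family of balls $B_i=B(x_i,\delta d_W(x_i))$, centered on $\operatorname{supp}\mu$, for which the balls $\frac1{20}B_i$ are disjoint. The balls $\frac14B_i$ cover $\operatorname{supp}\mu$, and the $B_i$ split into $C_n$ disjoint families. Keep a family whose quarter balls carry a proportion $c_n$ of $\mu$.

Rescale $B_i$ to the unit ball. The matrix $Df(x_i)/J_f(x_i)^{1/n}$ lies in a compact set of matrices of determinant one. Approximate it by a member $M$ of a fixed, sufficiently fine, finite net in that set.

For small $r$, the closed cubes of the $r$-grid that meet $B(0,\frac14)$ lie in $B(0,\frac13)$. They split by parity into $2^n$ disjoint families. Choose one carrying at least $2^{-n}$ of the $\mu$-measure of $B(0,\frac14)$. Comparing volumes shows that, for small $r$, the unit ball contains at least as many disjoint translates of $M^{-1}[0,r]^n$ as there are chosen cubes. By the disc theorem, a compactly supported diffeomorphism of the ball has the form $x\mapsto M^{-1}x+\text{const}$ on each chosen cube. Use it for $F$ on $B_i$.

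Property (3) follows from (4.1). Only finitely many model diffeomorphisms occur, and subdividing their isotopies writes each as a composition of maps $C^1$-close to the identity. This gives (1). ∎

**Lemma 5.2.** *Given $\Lambda$ and $h>1$, there are $\epsilon$ and $L$ with the following property. Let $B\subset B'$ be concentric balls whose radii differ by $r$. Suppose $|V|\le\epsilon r^n$ and $A\subset V\cap B$ is measurable. Then there is a map $F$, supported in $B'$, which is $L$-tame and $h$-regular on $V$ and satisfies $|F(A)|\ge\Lambda|A|$.*

*Proof.* Put $W_N=V^{\tau_1}$ and $W_{j-1}=(W_j)^{\tau_2}$, where $N,\tau_2,\tau_1$ will be chosen in that order. Choose $\epsilon$ last, so that $d_{W_0}\le r/10$. Let $\chi$ be a cutoff equal to $1$ on $B$, supported within $r/2$ of $B$, with $|D^k\chi|\le C_nr^{-k}$ for $k\le2$.

Let $v_j$ be the field of Lemma 2.2 for $W_j\subset W_{j-1}$, and put $\psi_j=\mathrm{id}-t\chi v_j$. For a small $t=t(n)$, this map is $C_n$-tame on $W_j$, and $J_{\psi_j}\ge1+t/2$ on $W_j\cap B$. The maps $g_j=\psi_1\circ\dots\circ\psi_j$ are regular on $W_j$, with constants depending only on $j$. If $\tau_2$ is small, (4.1) gives
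$$J_{g_j}\ge(1+t/4)J_{g_{j-1}}\quad\text{on }W_j\cap B.$$
So $J_{g_N}\ge(1+t/4)^N$ on $A$.

Apply Lemma 5.1 to $g_N$ on $W_N$, with $\sqrt h$ in place of $h$, and with $\mu$ equal to Lebesgue measure on a compact subset of $A$ of measure at least $|A|/2$. We get a map $g=g_N\circ F_1$, tame on $W_N$ and supported in $B'$, with $H_g\le\sqrt h$ on $G$ and
$$|g(A\cap G)|\ge c_n(1+t/4)^N|A|.$$
Choose $N$ so that the right side is at least $\Lambda|A|$.

Finally apply Proposition 4.1 to $g$ with $h_0=\sqrt h$ and $h_1=h$. This determines $\tau_1$. It does not change $g$ on $G$ or outside $B'$. ∎

Repeating Lemma 5.2 many times would make the distortion accumulate. We avoid this by keeping the map regular on a large neighborhood of the given set. After each repetition we give up part of that neighborhood and use Proposition 4.1 to restore the original bounds.

**Proposition 5.3.** *For $1<h\le2$ there is a $c(h)>0$ with the following property. Suppose $U\subset B(0,2)$ and $|U\cap B(0,1)|\ge a>0$. Then there is a map $F$, supported in $B(0,\frac54)$ and $L$-tame on $U$, with*
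$$H_F\le h\ \text{ on }U,\qquad|F(U)|\ge c(h).$$
*The constant $L$ depends only on $h$ and $a$.*

*Proof.* Let $C_0$ be the constant given by the composition rule for two $2$-regular maps. Let $\tau,L_0$ be given by Proposition 4.1 for $C_0$, $h_0=\sqrt h$ and $h_1=h$. Put
$$\sigma=150^{-n}\tau,\qquad\theta=2^{-n}\sigma,\qquad\Lambda=L_0/\theta,$$
and let $c>0$ be small in terms of these constants and $h$.

Write $B_k=B(0,1+2^{-k})$ and $U_k=U\cap B_k$. Let $m\ge0$ be the least integer with $|U_m|\ge c\theta^m$. It is bounded in terms of $a$ and $h$. We shall obtain $c(h)=c\theta^2$. If $m\le2$, the identity works, so assume $m\ge3$.

For $2\le k\le m$ put $W_k=(U_{k-2})^{\sigma^k}$. By downward induction we construct maps $f_k$ such that

$$f_k\text{ is supported in }B_k,\qquad f_k\text{ is tame and $h$-regular on }W_k,\qquad|f_k(U_k)|\ge c\theta^k.\tag{5.1}$$

The tameness constant will depend only on $h$ and $m-k$. We start with $f_m=\mathrm{id}$ and finish with $F=f_2$.

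Suppose $f_k$ is given, with $k\ge3$, and put $V=(U_{k-2})^{\sigma^{k-1}}\subset W_k$.

**Step 1: it suffices to work on $V$.** By the minimality of $m$,
$$|W_{k-1}|\le5^n\sigma^{1-k}c\theta^{k-3}=5^nc\,\theta^{-2}2^{-n(k-1)}.$$
As $c$ is small, every ball in $W_{k-1}$ has diameter less than $2^{-k}$. If such a ball meets the $2^{-k}$-neighborhood of $B_{k-1}$, it lies in $B_{k-2}$. Hence $V$ and $W_{k-1}$ coincide in that neighborhood, and $d_V=d_{W_{k-1}}$ on $\overline{B_{k-1}}$. A map supported in $B_{k-1}$ that is tame and $h$-regular on $V$ is therefore tame and $h$-regular on $W_{k-1}$.

In particular, if $|f_k(U_k)|\ge c\theta^{k-1}$, we may take $f_{k-1}=f_k$. Assume from now on that $|f_k(U_k)|<c\theta^{k-1}$.

**Step 2: enlarging the image.** Put $W=(U_{k-2})^{10^n\sigma^k}$. If $B$ is one of the heavy balls forming $W$, then $10B\subset W_k$, so $J_{f_k}$ varies by at most a factor $C_n$ on $5B$. By the Vitali lemma, and because $f_k$ is the identity off $B_k$,
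$$|f_k(W)|\le C_n\sigma^{-k}|f_k(U_{k-2})|\le C_n\sigma^{-k}(c\theta^{k-1}+c\theta^{k-2})\le 2C_nc\,\theta^{-2}2^{-nk}.$$
Since $c$ is small, Lemma 5.2 applies to the open set $f_k(W)$, its subset $f_k(U_k)$, and the balls $B_k\subset B_{k-1}$. Call the resulting map $F_1$, and put $g=F_1\circ f_k$. Then $g$ is supported in $B_{k-1}$, is tame and $C_0$-regular on $W$, and satisfies $|g(U_k)|\ge\Lambda c\theta^k$.

**Step 3: restoring the bounds.** By (2.1), $V^\tau\subset W$. Proposition 4.1 gives a map $F_2$, supported in $B_{k-1}$, such that $f_{k-1}=g\circ F_2$ is tame and $h$-regular on $V$. Since $U_k\subset V$,
$$|f_{k-1}(U_{k-1})|\ge|g(U_k)|/L_0\ge c\theta^{k-1}.$$
This is (5.1) for $k-1$. ∎

## 6. Non-removability of sets of positive volume

**Lemma 6.1.** *Given $L$ and $\delta>0$, there is a $C$ with the following property. Let $F$ be $L$-tame on $U$ and supported in $Z$, and let $\ell>0$. Then there is a $C$-biLipschitz diffeomorphism $\tilde F$, equal to the identity outside the $\ell$-neighborhood of $Z$, with*
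$$|\tilde F-F|\le\ell,\qquad|D^2\tilde F|\le C/\ell,\qquad|D\tilde F-DF|\le\delta\ \text{ where }d_U\ge\ell.$$

*Proof.* Mollify each $\psi_i-\mathrm{id}$ at radius $\theta\ell$. It stays $\frac12$-Lipschitz, changes by at most $\theta\ell$, and has second derivatives at most $C_n/(\theta\ell)$. The partial compositions change by at most $2^{L+1}\theta\ell$.

If $d_U(x)\ge\ell$, then $|D^2\psi_i|\le2L/\ell$ on the ball of radius $2^{-L-1}\ell$ about $\psi_{i+1}\circ\dots\circ\psi_N(x)$. So for small $\theta$, each factor in the chain rule for $DF(x)$ changes by at most $C(L)\theta$. Fix $\theta$ small in terms of $L$ and $\delta$. ∎

Fix a compact set $K$ and a number $1<h_*<2$. An *$\ell$-cube* is a closed dyadic cube of side $\ell$. It is *$\tau$-full* if $|Q\setminus K|\le\tau|Q|$. A *$(C,\ell)$-map* is a $C$-biLipschitz diffeomorphism with $|D^2f|\le C/\ell$.

The next proposition is the inductive step for Theorems 1.1 and 1.2. It is essential that $C'$ does not depend on $\tau'$ or $\ell'$.

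**Proposition 6.2.** *Given $C$ and $h_*\le h<h'$, there are $\tau$ and $L$ with the following property. Let $E$ be a union of $\tau$-full $\ell$-cubes, and let $f$ be a $(C,\ell)$-map with $H_f\le h$ off $E$. Then there is a $C'$ such that, for every $\tau'\in(0,1)$ and all sufficiently small dyadic $\ell'$, there is a $(C',\ell')$-map $f'$ satisfying:*

1. *$f'=f$ off $E$, and $|f^{-1}\circ f'-\mathrm{id}|\le L\ell$;*
2. *$H_{f'}\le h'$ on every $\ell'$-cube that is not $\tau'$-full.*

*With $c>0$ depending only on $n$ and $h_*$, we can also arrange whichever we prefer of the following:*

- **(a)** *$H_{f'}\le h'$ on a union of $\ell'$-cubes in $E$ of measure at least $c|E|$;*
- **(b)** *$|f'(E\setminus K)|\ge c|f(E)|$, provided that $K$ is nowhere dense.*

*Proof.* **Step 1: creating almost conformal cubes.** Let $W$ be the union of the interiors of the cubes of $E$. Then $f$ is $C^2$-regular on $W$. Take the measure $dx$ in case (a) and $J_f\,dx$ in case (b). Let $\mu$ be its restriction to $\{d_W\ge\delta_0\ell\}$, where $\delta_0=\delta_0(C)$ is so small that half the mass of $E$ is retained.

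Lemma 5.1, with $\sqrt{h_*}$ in place of $h$, gives a map $F_0$ and a set $G$. The map $g=f\circ F_0$ is a $(C_1,\ell)$-map, with $C_1$ depending only on $C$ and $h_*$. It equals $f$ off $E$, and $H_g\le\sqrt{h_*}$ on $G$. We have $|G|\ge c_n|E|$ in case (a), and $|g(G)|\ge c_n|f(E)|$ in case (b).

**Step 2: correcting the distortion.** Let $X$ be the union of the $\ell'$-cubes in $E$ that are not $\tau'$-full, and let $U$ be the open $\ell'$-neighborhood of $X$. By the Lebesgue density theorem and the fact that $K$ is closed,
$$\chi_X\to\chi_{E\setminus K}\quad\text{and}\quad\chi_U\to\chi_{E\setminus K}\quad\text{in }L^1\text{ as }\ell'\to0.\tag{6.1}$$
So for small $\ell'$, the set $U$ has density at most $C_n\tau$ in every ball of radius at least $\ell$.

Fix $h<h_0<h_1<h'$, and let $\tau_1$ be given by Proposition 4.1 for $C_1^2,h_0,h_1$. If $\tau$ is small compared with $\tau_1$, then (2.1) shows that $U^{\tau_1}$ contains no ball of radius $\ell$. So $g$ is $C_1^2$-regular on $U^{\tau_1}$.

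Proposition 4.1 gives a map $F_1$, tame on $U$, with $H_{g\circ F_1}\le h_1$ on $U$. It is biLipschitz and is the identity off $U^{\tau_1}$, so it moves points at most $L_1\ell$, with $L_1$ depending only on $C,h_*,h,h'$. It is supported in $\{H_g\ge h_0\}$. This is a compact subset of $\operatorname{int}E\setminus G$, independent of $\ell'$.

**Step 3: enlarging the image.** In case (a) let $F=F_1$.

In case (b), choose in each cube $Q$ of $G$ a concentric ball $B_Q$ whose diameter is half the side of $Q$. Since $K$ is nowhere dense, (6.1) shows that $|U\cap\frac12B_Q|\ge\frac12|\frac12B_Q\setminus K|>0$ for small $\ell'$. Apply Proposition 5.3, rescaled, to each $U\cap B_Q$, with $\sqrt{h_*}$ in place of $h$. Together the resulting maps form a map $F_2$ supported in $\bigcup\frac58B_Q$. Put $F=F_1\circ F_2$.

The supports of $F_1$ and $F_2$ have disjoint closures. So $F$ is tame on $U$, with a constant independent of $\tau'$ and $\ell'$, and $H_{g\circ F}\le h_1$ on $U$. Since $J_g$ varies by at most a factor $4$ on each $Q$,
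$$|g\circ F(U\cap G)|\ge c_1|f(E)|,\qquad c_1=c_1(n,h_*)>0.\tag{6.2}$$

**Step 4: smoothing.** Apply Lemma 6.1 at scale $\ell'$, with a small $\delta$ independent of $\tau'$ and $\ell'$, and put $f'=g\circ\tilde F$. This is a $(C',\ell')$-map, with $C'$ as required.

Let $\ell'$ be small. Then $\tilde F$ is the identity off $E$, and in case (a) also near $G$. This gives (1) and (a). On $X$ we have $d_U\ge\ell'$, so $Df'$ is close to $D(g\circ F)$ there. Thus $H_{f'}\le h'$ and $J_{f'}\ge\frac12J_{g\circ F}$ on $X$, and (2) follows. Finally, (6.1) and the uniform Lipschitz bound allow us to replace $U$ by $X\setminus K$ in (6.2) with negligible loss. This gives (b). ∎

For the next two proofs, fix $h_*=h_0<h_1<\dots<\min(2,1+\eta)$. We apply Proposition 6.2 repeatedly, with $h=h_k$ and $h'=h_{k+1}$. At each stage we first learn $C_k$, which determines $\tau_k$ and $L_k$. Only then do we choose $\ell_k<\ell_{k-1}$ and obtain the $(C_k,\ell_k)$-map $f_k$.

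We always require $C_kL_k\ell_k\le2^{-k}\delta$, for a prescribed $\delta>0$. By (1), both $f_k$ and $f_k^{-1}$ then converge uniformly. The limit $f$ is a homeomorphism within $2\delta$ of $f_0$.

*Proof of Theorem 1.2.* Start with $f_0=\mathrm{id}$ and use option (b). Let $E_k$ be the union of all $\tau_k$-full $\ell_k$-cubes. By (2), $H_{f_k}\le h_k$ off $E_k$, so the induction can continue.

Let $N_k$ be the closed $\sqrt n\,\ell_k$-neighborhood of $K$. It contains $E_j$ for all $j\ge k$. Choose $\ell_k$ so small that also
$$C_k^n\big(|N_k\setminus K|+|K\setminus E_k|\big)\le2^{-k}.$$
Since $f_{k+1}(E_k)=f_k(E_k)$, option (b) gives
$$|f_{k+1}(K)|\le|f_k(K\setminus E_k)|+(1-c)|f_k(E_k)|\le(1-c)|f_k(K)|+2^{-k}.$$
Hence $|f_k(K)|\to0$.

Off $N_k$ we have $f=f_k$. So $f$ is $(1+\eta)$-quasiconformal off $K$, and
$$|f(K)|\le|f(N_k)|=|f_k(N_k)|\le|f_k(K)|+2^{-k}\to0.\qquad∎$$

To rule out quasiconformality in the other two theorems we use the following device. For each $j$, let $g_j$ be a volume-preserving diffeomorphism, compactly supported in the open unit cube, that is affine with dilatation greater than $j$ near the center. The flow of a divergence-free field with a linear saddle provides one. There are points with
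$$|x-y|=|x-z|,\qquad|g_j(x)-g_j(y)|>j|g_j(x)-g_j(z)|,$$
and the inequality persists for maps uniformly close to $g_j$.

A quasiconformal homeomorphism of $\mathbb R^n$ is quasisymmetric [8, Chapter 11], so it admits a uniform bound on such ratios. Let $Q_j$ be disjoint closed cubes converging to a point $x_0$. A homeomorphism that equals a rescaled close approximation of $g_j$ on each $Q_j$, and the identity elsewhere, is therefore not quasiconformal.

*Proof of Theorem 1.1.* The given set contains a compact set $K$ of positive measure that misses all hyperplanes $x_i=\text{rational}$. This $K$ is totally disconnected.

Fix $j$ and start with $f_0=g_j$, which is a $(C_0,\ell)$-map for all $\ell\le1$. Choose $\ell_0$ with $C_0L_0\ell_0\le\delta$, and let $E_0$ be the unit cube. Suppose for the moment that $|E_0\setminus K|\le\tau_0\ell_0^n$. Then all $\ell_0$-cubes in $E_0$ are $\tau_0$-full.

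Use option (a). Let $E_{k+1}$ be the union of the $\tau_{k+1}$-full $\ell_{k+1}$-cubes in $E_k$, other than those given by (a). Then $H_{f_{k+1}}\le h_{k+1}$ off $E_{k+1}$, and $|E_{k+1}|\le(1-c)|E_k|$.

The set $\bigcap E_k$ is compact and has measure zero. It lies in $K$, because every full cube meets $K$. The limit map equals $f_k$ off $E_k$. So it is $(1+\eta)$-quasiconformal off $\bigcap E_k$, is the identity outside the unit cube, and is within $2\delta$ of $g_j$.

Now let $x_0\in K$ be a density point of $K$. We can choose disjoint cubes $Q_j\to x_0$ in which $K$ has density as close to $1$ as the construction for $g_j$ requires. Perform that construction in each $Q_j$, after rescaling. Let $E$ consist of $x_0$ and the resulting null sets. ∎

## 7. Small non-removable sets for locally biLipschitz maps

Let $e$ be the Euclidean metric. We need a version of the Nash–Kuiper construction by diffeomorphisms of the ambient space.

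**Lemma 7.1.** *Let $\Phi$ be a diffeomorphism of $\mathbb R^n$, $m$ a smooth Riemannian metric on $\mathbb R^n$, $\Sigma$ a hyperplane, $\chi\in C_c^\infty(\Sigma)$ and $\delta>0$. There is a diffeomorphism $\tilde\Phi$, within $\delta$ of $\Phi$ and equal to it outside the $\delta$-neighborhood of $\operatorname{supp}\chi$, such that at every point of $\Sigma$*
$$|\tilde\Phi^*e-\Phi^*e-\chi^2m|<\delta$$
*as quadratic forms on $\mathbb R^n$.*

*Proof.* As in [15], write $\chi^2m$ as a finite sum of forms $a^2d\ell^2$, with $\ell$ linear and $a$ smooth and supported in $\operatorname{supp}\chi$. Split each form into $t^{-2}$ equal parts. It suffices to add $t^2a^2d\ell^2$ with an error $O(t^3)$, where the constant depends only on $a$, $\ell$, and upper and lower bounds for the current metric on $\operatorname{supp}\chi$. The total error is then $O(t)$, and for small $t$ those bounds persist.

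Let $\Phi$ now denote the current map. Use it to transport $a$ to $\Sigma'=\Phi(\Sigma)$ and $\ell$ to the target space. Let $\nu$ be the unit normal of $\Sigma'$. Write $\xi=a\nabla\ell=\xi'+\beta\nu$, with $\xi'$ tangent to $\Sigma'$, and note that $\xi=O(1)$. With $c=\cos N\ell$, define on $\Sigma'$
$$u=\frac aN\Big(\sqrt2\,t\sin(N\ell)\,\nu-\frac{t^2}4\sin(2N\ell)\,\xi'\Big),$$
$$b=-\sqrt2\,tc\,\xi'+t^2\Big(\beta\xi'+\big(\tfrac12\beta^2-c^2|\xi'|^2\big)\nu\Big).$$

Let $s$ be signed distance to $\Sigma'$, let $\pi$ be nearest point projection, and let $\zeta$ be a cutoff equal to $1$ near $0$. Put
$$w=\zeta(s/\delta_1)\,u\circ\pi+s\,\zeta(s/\delta_2)\,b\circ\pi.$$
Choose $\delta_1$ small, then $N$ large, then $\delta_2$ small. Then $|Dw|=O(t)$ everywhere, and $w$ is as small, and supported as close to $\operatorname{supp}a$, as we wish. On $\Sigma'$ we have $Dw=tA+t^2B+O(t^3)$, where
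$$A=\sqrt2\,c\,(\nu\otimes\xi'-\xi'\otimes\nu),$$
$$B=(\tfrac12-c^2)\,\xi'\otimes\xi'+\Big(\beta\xi'+\big(\tfrac12\beta^2-c^2|\xi'|^2\big)\nu\Big)\otimes\nu.$$
Here $A^T=-A$ and $A^TA+B+B^T=\xi\otimes\xi$. Hence
$$(I+Dw)^T(I+Dw)=I+t^2\xi\otimes\xi+O(t^3).$$
Replace $\Phi$ by $(\mathrm{id}+w)\circ\Phi$. ∎

Put $\Lambda=1+\eta$ and $\mathcal I=(\Lambda^{-n},\Lambda^n)$. A point is *bad* for a diffeomorphism $f$ if some singular value of $Df$ there lies outside $(\Lambda^{-1},\Lambda)$. A pair $(f,\Omega)$ is *admissible* if $\Omega$ is a bounded open set containing all bad points and $J_f\in\mathcal I$ everywhere.

**Lemma 7.2.** *Given an admissible pair $(f,\Omega)$ and $\delta>0$, there is an admissible pair $(f',\Omega')$ such that:*

1. *$\overline{\Omega'}\subset\Omega$, and $f'=f$ off $\Omega$;*
2. *$f'$ and its inverse are within $\delta$ of $f$ and its inverse;*
3. *the components of $\overline{\Omega'}$ have diameter less than $\delta$;*
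4. *each of $\overline{\Omega'}$ and $f'(\overline{\Omega'})$ is covered by balls with radii $r_i<\delta$ and $\sum\varphi(r_i)<\delta$.*

*Proof.* Shrinking $\Omega$, we may assume it is the interior of a finite union of cubes $Q$ from a very fine grid.

**Step 1: cutting.** Write $f=\Psi\circ\Phi^{-1}$, where at first $\Phi=\mathrm{id}$ and $\Psi=f$. Put $m_1=\Phi^*e$ and $m_2=\Psi^*e$. The point $\Phi(x)$ fails to be bad exactly when
$$m_1<\Lambda^2m_2\quad\text{and}\quad m_2<\Lambda^2m_1\quad\text{at }x.\tag{7.1}$$

Suppose (7.1) holds outside a compact subset of an open set $O$, and let $\Sigma$ be a hyperplane. Choose $\chi\in C_c^\infty(O\cap\Sigma)$ with $0\le\chi\le1$, equal to $1$ at the points of $\Sigma$ where (7.1) fails. The forms $m_1+\chi^2m_2$ and $m_2+\chi^2m_1$ satisfy (7.1) at every point of $\Sigma$. By Lemma 7.1 we can alter $\Phi$ and $\Psi$ inside $O$ so that (7.1) holds outside a compact subset of $O\setminus\Sigma$.

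Starting from $O=\Omega$, do this for each grid hyperplane that meets $\Omega$. The bad points of the new map $f_1=\Psi\circ\Phi^{-1}$ then lie in the disjoint domains $D=\Phi(\operatorname{int}Q)$. The alterations can be made uniformly small and confined to a thin neighborhood of the grid. So $D$ and $D^*=f_1(D)$ have small diameter, and $|D^*|/|D|$ is close to $|f(Q)|/|Q|\in\mathcal I$. Thus $|D^*|=\lambda^n|D|$ for some $\lambda\in(\Lambda^{-1},\Lambda)$.

All further changes take place in compact subsets of the domains $D$. This ensures (2).

**Step 2: filling.** The domains $D$ and $D^*$ are diffeomorphic images of a cube. The number of closed $r$-grid cubes in $D$ and the number of closed $\lambda r$-grid cubes in $D^*$ are therefore both $|D|r^{-n}+O(r^{1-n})$. Discard the excess, and shrink each remaining cube about its center by the factor $1-\theta$. We obtain equally many disjoint cubes $R_i\subset D$ and $R_i^*\subset D^*$.

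By the disc theorem, there is a diffeomorphism $f_2:D\to D^*$, equal to $f_1$ near $\partial D$, that has the form $x\mapsto\lambda x+\text{const}$ near $R_i$ and takes $R_i$ onto $R_i^*$. Its bad points in $D$ form a compact subset of the connected open set $D'=D\setminus\bigcup R_i$. Also $|f_2(D')|=\lambda^n|D'|$.

Each of $D'$ and $f_2(D')$ is covered by $O(r^{1-n})$ balls of radius $r$ together with $O(r^{-n}\theta^{1-n})$ balls of radius $\theta r$. The corresponding $\varphi$-sum is
$$O\big(r^{1-n}\varphi(r)\big)+O\big(r^{-1}(\theta r)^{1-n}\varphi(\theta r)\big).$$
This is as small as we wish, if first $r$ and then $\theta$ are chosen small.

**Step 3: correcting the Jacobian.** Take $\chi\in C_c^\infty(D')$ with $0\le\chi\le1$, equal to $1$ on a large compact set containing the bad points. Then $\omega=\int\chi J_{f_2}/\int\chi$ is close to $\lambda^n$. So
$$J'=\chi\omega+(1-\chi)J_{f_2}$$
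takes values in $\mathcal I$, agrees with $J_{f_2}$ outside a compact subset of $D'$, and has the same integral over $D'$.

Moser's theorem [14], in its compactly supported form, says that two such densities on a connected open set differ by a compactly supported diffeomorphism. Thus $J_{f_2\circ\psi}=J'$ for some compactly supported diffeomorphism $\psi$ of $D'$.

Put $f'=f_2\circ\psi$ on each $D$ and $f'=f_1$ elsewhere. The bad points of $f'$ form a compact subset of $\bigcup D'$. Let $\Omega'$ be a neighborhood of them whose closure lies in $\bigcup D'$. ∎

*Proof of Theorem 1.4.* Let $g_j$ be as in Section 6, rescaled to disjoint cubes $Q_j\to x_0$. The pair $(g_j,\operatorname{int}Q_j)$ is admissible. Apply Lemma 7.2 repeatedly, with $2^{-k}\delta$ in place of $\delta$, to get pairs $(f_k,\Omega_k)$.

The maps and their inverses converge uniformly. The limit is a homeomorphism, as close to $g_j$ as we wish, that equals $f_k$ off $\Omega_k$. It is therefore smooth and locally $\Lambda$-biLipschitz off $E^j=\bigcap_k\overline{\Omega_k}$, and it maps $\overline{\Omega_k}$ onto $f_k(\overline{\Omega_k})$. By (3), $E^j$ is totally disconnected. By (4), both $E^j$ and its image have $\mathcal H^\varphi$-measure zero.

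Let $f$ equal this homeomorphism on each $Q_j$ and the identity elsewhere, and let $E=\{x_0\}\cup\bigcup E^j$. As shown in Section 6, $f$ is not quasiconformal. ∎
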